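\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cN}{{\cal N}}
\newcommand{\rd}{{\rm d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title{The transition temperature of a low density Bose gas\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
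\maketitle

\begin{abstract}
Bosons on a two-dimensional torus interact through a repulsive potential of
finite range and scattering length $a$; hard discs are allowed. The volume tends
to infinity at a fixed small density $\varrho$. Set
$$
T_*=\frac{4\pi\varrho}{\log|\log\varrho a^2|}\,.
$$
We prove that at temperature $\theta T_*$, for every fixed $0<\theta<1$ and all
sufficiently small $\varrho$, the one-particle density matrix is bounded above
and below by inverse powers of the distance. For $\theta>1$ it is known to decay
exponentially. The gas therefore has a Berezinskii--Kosterlitz--Thouless phase,
and its transition temperature is asymptotic to $T_*$, as predicted by Popov and
by Fisher and Hohenberg.
\end{abstract}

\section{Introduction}

The rigorous theory of dilute Bose gases seeks to recover the predictions of
physics from the many-body Hamiltonian alone. For the energy this has largely
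been achieved. In three dimensions Erd\H os, Schlein and Yau \cite{ESY} obtained
an upper bound with a correction of the Lee--Huang--Yang order. The exact
constant was reached by Yau and Yin \cite{YY}, the lower bound by Fournais and
Solovej \cite{FSo}, and the upper bound for hard spheres in \cite{BBCOS}. Energy
asymptotics, however, do not control correlations at arbitrarily large distances,
so they do not tell which phase the gas is in. Condensation of the
three-dimensional gas in the thermodynamic limit was proved in the recent
preprints \cite{O}, at very low temperatures. In this paper we treat the
two-dimensional gas and locate its phase transition.

In the plane there is no condensation at positive temperature \cite{H}.
Berezinskii \cite{B} and Kosterlitz and Thouless \cite{KT} predicted instead that
the decay of the one-particle density matrix $\gamma$ changes from exponential to
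algebraic as the temperature $T$ is lowered. For a dilute gas the change is
expected at
\be\label{Tstar}
T\approx T_*:=\frac{4\pi\varrho}{\log|\log\varrho a^2|}\,,
\ee
in units where $\hbar=2m=k_B=1$. This formula is due to Popov \cite{P} and to
Fisher and Hohenberg \cite{FH}. It is supported by simulations \cite{PRS} and by
the Bogoliubov approximation \cite{NRS}.

Seiringer and Ueltschi \cite{SU} proved one half of \eqref{Tstar}: $\gamma$
decays exponentially when $T\geq(1+o(1))T_*$. Deuchert, Mayer and Seiringer
\cite{DMS,MS} computed the first interaction correction to the free energy and
found that it changes form at $T_*$; see \cite{HJ} for a finer upper bound. These
results give no lower bound on $\gamma$ at large distances. For classical rotators
such a bound is the theorem of Fr\"ohlich and Spencer \cite{FS}, which has been
reproved in \cite{EL,AHPS} and extended to random environments in \cite{DG,DEG}.
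Those proofs use Gaussian expansions or correlation inequalities that are not
known for the Bose gas. We prove the other half of \eqref{Tstar}. If
$T=\theta T_*$ with $\theta<1$, and $\eta>0$, then for small $\varrho$
\be\label{intro}
cT\,(\xi/|z|)^{\eta}\le\gamma(z)\le C\varrho\,(\xi/|z|)^{cT/\varrho},
\qquad \xi:=\big(|\log\varrho a^2|/\varrho\big)^{1/2},
\ee
for $|z|\geq C\xi$, uniformly in the volume. We do not determine the exact
exponent, and we do not treat the windows $T=(1+o(1))T_*$ and $T=o(T_*)$.

The proof uses the Brownian loop representation. We first show that for $T<T_*$
all but a very sparse set of squares of side comparable to $\xi$ are visited by
many pieces of long loops. The constant in \eqref{Tstar} enters at this point. We
then cut out some of these pieces and reconnect their ends in all possible ways.
This produces an integer flow on $\bZ^2$ in a random environment, and $\gamma(z)$
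is bounded below by the weight of a source and a sink at distance $|z|$. A general
result on such flows, Theorem~\ref{thm:flow}, shows that this weight is at least a
power of $|z|$. Its proof uses neither Gaussian weights nor correlation
inequalities.

Resampling a small movable family of paths, under joint exponential bounds on
defective cells, is also the approach of \cite{O}. There the long distance step
uses paths with exponential intersection tails, which do not exist in the plane.
Our decomposition of the defects into islands is the one of G\'acs, as presented
in \cite{DRS}. Shifting a configuration in two opposite directions, rigidly on bad
clusters, goes back to Pfister \cite{Pf} and Richthammer \cite{Ri}. The upper
bound in \eqref{intro} follows the method of \cite{McS,KoT}.

\section{Setup}

Let $\Lambda=(\bR/L\bZ)^2$. The potential $V\geq0$ is radial, vanishes for
$|x|>1$, and is bounded below by a positive constant near the origin. It is
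bounded apart from a possible hard core. Its scattering length is $a$. On the
bosonic Fock space, with creation and annihilation operators $a_x^+,a_x$ and
number operator $\cN$, let
$$
H=\bigoplus_{N\geq0}\Big(-\sum_{i=1}^N\Delta_i+\sum_{i<j}V(x_i-x_j)\Big),\qquad
\langle\,\cdot\,\rangle=\frac1Z\Tr\big(\,\cdot\;e^{-\beta(H-\mu\cN)}\big),
\qquad\beta=\frac1T .
$$
The partition function $Z$ is finite for every $\mu$, because $V$ is superstable.
We fix $\mu$ by $\langle\cN\rangle=\varrho L^2$ and put
$\gamma(x-y)=\langle a_x^+a_y\rangle$.

Let $p_t$ be the kernel of $e^{t\Delta}$, let $W^t_{xy}$ be the corresponding
bridge measure, of mass $p_t(x-y)$, and let $W=\int W^t_{xy}\,\rd x\,\rd y$; the
duration will be clear from the context. We write $W(g)=\int g\,\rd W$, and
likewise for other measures. A {\it leg} is a path of duration $\beta$. A path of
duration $m\beta$ consists of $m$ legs, whose starting positions are its
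{\it points}. The interaction of a family of paths is
$$
U=\sum_{\{\omega,\omega'\}}\int_0^\beta V(\omega(t)-\omega'(t))\,\rd t,
$$
where the sum is over all pairs of distinct legs. We use the following form of the
Feynman--Kac formula \cite{G}:
\be\label{FK}
Z=\sum_{n\geq0}\frac1{n!}\int e^{-U}\rd\bL^{\otimes n},\qquad
\bL=\sum_{m\geq1}\frac{e^{m\beta\mu}}m\int W^{m\beta}_{xx}\,\rd x .
\ee
Normalizing \eqref{FK} gives a law $\bP$ on finite families of loops. It is
invariant under shifts of time, and its points are distributed as the particle
positions in the Gibbs state. We write $N(D)$ for the number of points in $D$. To
obtain $Z\langle\prod a^+_{x_i}\prod a_{y_i}\rangle$, one adds in \eqref{FK} open
paths from $y_i$ to $x_{\pi(i)}$, with weights
$\sum_{m\geq1}e^{m\beta\mu}W^{m\beta}_{y_ix_{\pi(i)}}$, and sums over the
permutations $\pi$. By the commutation relations, the opposite order of the
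operators corresponds to allowing $m=0$, with $W^0_{yx}=\delta(y-x)$. Since
$V\geq0$, dropping interactions gives
\be\label{poisson}
\bE\prod_{\text{loops }\sigma}(1+g(\sigma))\le e^{\bL(g)}\quad(g\geq0),\qquad
\gamma(z)\le\sum_{m\geq1}e^{m\beta\mu}p_{m\beta}(z).
\ee

\section{The transition}\label{sec:main}

Recall $T_*$ and $\xi$ from \eqref{Tstar} and \eqref{intro}.

\begin{theorem}\label{main}
Let $T=\theta T_*$ with $\theta>0$ fixed.

{\rm(a)} Suppose that $\theta<1$, and let $\eta>0$. There are $\varrho_0,c,C>0$,
depending only on $V,\theta,\eta$, such that for $\varrho\le\varrho_0$, all
sufficiently large $L$, and $C\xi\le|z|\le L/C$,
$$
cT\,(\xi/|z|)^{\eta}\le\gamma(z)\le C\varrho\,(\xi/|z|)^{cT/\varrho}.
$$

{\rm(b)} Suppose that $\theta>1$. For sufficiently small $\varrho$ there are
$c_\varrho,C_\varrho>0$ such that $\gamma(z)\le C_\varrho e^{-c_\varrho|z|}$ for
all sufficiently large $L$.
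\end{theorem}

Part (b) is the result of \cite{SU}. We include it because in our setting it
follows at once from \eqref{poisson} and the next lemma.

\begin{lemma}\label{lm:mu}
As $\varrho\to0$, the limit points of $\mu$ for $L\to\infty$ satisfy
$\mu\xi^2=8\pi(1+\theta)+o(1)$ if $\theta<1$, and they are negative if
$\theta>1$.
\end{lemma}

\pf Let $f$ and $f_0$ be the free energies per unit volume of the interacting and
the ideal gas. The main theorems of \cite{DMS,MS} state that, as
$\varrho a^2\to0$ with $\beta\varrho$ bounded below,
$$
f(\beta,\varrho)=f_0(\beta,\varrho)+\frac{4\pi\varrho^2}{|\log\varrho a^2|}
\big(2-[1-T/T_*]_+^2+o(1)\big).
$$
We apply this at the density $s\varrho$, with $s>0$ fixed and the same $\beta$:
$$
(f-f_0)(\beta,s\varrho)=4\pi\varrho\,\xi^{-2}\big(2s^2-[s-\theta]_+^2+o(1)\big).
$$
The chemical potential of the ideal gas at density $s\varrho$ is
$T\log(1-|\log\varrho a^2|^{-s/\theta})$. Multiplied by $\xi^2$, it tends to $0$
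for $s>\theta$ and to $-\infty$ for $s<\theta$. By the equivalence of ensembles
\cite{Ru}, the limit points of $\mu$ lie between the one-sided derivatives of the
convex function $f(\beta,\cdot)$ at $\varrho$. Bounding these by difference
quotients with $s$ close to $1$ proves both claims. \epf

From now on $\theta<1$. Let $C_0$ be the lowest Dirichlet eigenvalue of a disc of
radius $1/40$, and define $b_0>0$ by $8\pi(1-\theta)b_0^2=C_0+3$. Given $z$,
choose $\ell=b\xi$ with $b\in[b_0,2b_0]$ such that $R=|z|/\ell$ is an even integer,
$R\geq20$. We take $\ell$ as the unit of length and keep the names
$\beta,\mu,L,V,\gamma$ for the rescaled quantities. Put $M=\log\ell$, so that the
range of $V$ is now $e^{-M}$. Since $2M\sim|\log\varrho a^2|$,
Lemma~\ref{lm:mu} gives, for small $\varrho$ and large $L$,
\be\label{scale}
\lambda:=\frac{\log M}{\beta M}=8\pi\theta b^2+o(1),\qquad
2\lambda+C_0+2\le\mu\le C .
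\ee
Thus $\beta\to0$, while $\beta M$ is of order $\log M$. Below, $c$ and $C$ depend
only on $V$ and $\theta$. The symbol $o(1)$ refers to $M\to\infty$ with all
auxiliary parameters fixed, and it is uniform in $L$ and $z$. We always take $M$
large.

Choose orthonormal coordinates in which $z=(R,0)$. Let $E$ be the set of nearest
neighbor edges of $\bZ^2\cap[-10R,10R]^2$, and identify each edge with its
midpoint. We call $S\subset E$ {\it separated} if its elements are at distance at
least $100$ from each other. The {\it rate} of a family of events $(A_e)_{e\in E}$
is the least $r$ such that
$$
\bP\Big(\bigcap_{e\in S}A_e\Big)\le r^{|S|}\qquad\text{for all }S\subset E .
$$
If this bound is known for separated sets, the rate is at most $r^c$, because every
$S$ has a separated subset of size at least $c|S|$. If two families have rate at
most $r$, their union has rate at most $2\sqrt r$. The events ``$A_{e'}$ occurs for
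some $e'$ within distance $20$ of $e$'' have rate at most $(Cr)^c$. Hence all these
operations preserve smallness of the rate.

\section{Estimates on the local density}

Divide $\Lambda$ into congruent squares, called {\it cells}, of side between $1/2$
and $1$. Put $t_1=\beta\lceil1/\beta\rceil$. A loop is {\it long} if its duration
is at least $3t_1$, and {\it short} otherwise. We use the same words for its points
and write $N=N_{\rm l}+N_{\rm s}$. By \eqref{poisson}, for $0\le u\le2$ and any
measurable set $D$,
\be\label{short}
\log\bE e^{u\beta N_{\rm s}(D)}
\le u\beta|D|\sum_{m\beta<3t_1}e^{m\beta(\mu+u)}p_{m\beta}(0)
\le u\Big(\frac{\lambda\beta M}{4\pi}+C\Big)|D| .
\ee
The long loops are controlled by the repulsion.

\begin{lemma}\label{lm:rep}
For every $K$ there is $C_K$ with the following property. If $\cD$ is a nonempty
union of cells, then $n$ independent Brownian paths of duration $t_1$, started
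anywhere in $\cD$, satisfy ${\rm E}\,e^{-U}\le\exp(-Kn+C_K\beta M|\cD|)$.
\end{lemma}

\pf Call a path typical if its points stay within distance $d$ of its start and at
least half of its legs have displacement at most $d\sqrt\beta$. A path is atypical
with probability at most $C/d^2$. For $d=d(K)$ large, at least half of the paths
are therefore typical, except with probability $e^{-Kn}$. Assume this, and
condition on the displacements of all legs, which makes the legs independent
bridges. At least $n/4\beta$ legs of small displacement start in a region covered
by $C_K|\cD|/\beta$ squares of side $\sqrt\beta$. From them we can form at least
$(n/4-C_Km|\cD|)/m\beta$ disjoint groups of $m$ legs that start in a common square.

We have $V\geq V_0:=c\,e^{2M}{\bf 1}(|x|\le ce^{-M})$. For one group let
$Y=\sum_{i<j}\int_{\beta/3}^{2\beta/3}V_0(\omega_i-\omega_j)\,\rd t$. In this time
interval each leg has a Gaussian position with variance of order $\beta$. Hence
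${\rm E}Y\geq c_Km^2$. In ${\rm E}Y^2$, two different pairs contribute at most
$C$, since each contains a leg that is not in the other. A repeated pair
contributes at most $C\int_0^\beta\min(e^{2M},1/t)\,\rd t\le CM$. For
$C_K\le m\le\sqrt M$ the Paley--Zygmund inequality gives
${\rm P}(Y\geq1)\geq c_Km^2/M$, and so ${\rm E}e^{-Y}\le\exp(-c_Km^2/M)$. The
groups are independent. The conditional expectation of $e^{-U}$ is thus at most
$$
\exp\Big(-\frac{c_Km}{\beta M}\Big(\frac n4-C_Km|\cD|\Big)\Big).
$$
It remains to take $m=\lceil4K\beta M/c_K\rceil$, which is of order $\log M$. \epf

For a function $h$ on $\Lambda$, let $\bar h$ be equal on each cell to the supremum
of $h$ there. For a function $g\geq0$ of a path, let $\|g\|$ be the maximum, over
all cells, of the integral of $g\,\rd W$ over the paths that start or end in the
cell. For a long point $x$, let $\sigma_x$ be the part of its loop that starts at
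$x$ and has duration $t_1$.

\begin{lemma}\label{lm:dens}
{\rm(a)} If $0\le h\le1$, then
$\log\bE\exp\big(\beta\sum_xh(x)\big)\le C\beta M\int\bar h$, where the sum is over
all points.

{\rm(b)} If $g\geq0$ is a function of paths of duration $\beta/2$ and
$\|g\|\le M^{-2}$, then
$$
\log\bE\prod_{{\rm legs}\ \omega}\big(1+g(\omega|_{[\beta/4,3\beta/4]})\big)
\le CM^2\,W(g).
$$

{\rm(c)} If $f\geq0$ is a function of paths of duration $t_1$ and
$\|e^f-1\|\le c$, then
$$
\log\bE\exp\Big(c\beta\sum_{x\ {\rm long}}f(\sigma_x)\Big)\le C\beta M\,W(e^f-1).
$$
\end{lemma}

\pf Let $\Theta<\infty$ be the maximum of $|\cD|^{-1}\log\bE e^{\beta N(\cD)}$ over
nonempty unions of cells. Writing $\bar h=\int_0^1{\bf 1}(\bar h>u)\,\rd u$ and
using H\"older's inequality, we get (a) with $\Theta$ in place of $C\beta M$. We
derive three inequalities and then bound $\Theta$.

{\it Step 1.} A segment is a sequence of distinct consecutive legs of a loop. Let
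$(t,s)$ be $(\beta,\beta/4)$ or $(3t_1,t_1)$, and let $g\geq0$ depend on the part
$[s,t-s]$ of a segment of duration $t$. For $X=(x_1,\dots,x_n)$ put
$$
\psi(X)^2=\Big\langle\prod_ia(p_s(\cdot-x_i))\prod_ia^+(p_s(\cdot-x_i))\Big\rangle .
$$
Let $\cI$ run over the sets of segments of duration $t$ without common legs.
Removing these segments leaves loops and open paths with $m\geq0$ legs. Drop the
interaction of the segments with this remainder, and integrate over their two end
parts. The description of correlation functions after \eqref{FK} and the Schwarz
inequality for $\langle\,\cdot\,\rangle$ give
\be\label{cut}
\bE\sum_\cI\prod_{\sigma\in\cI}g(\sigma)\le\sum_n\frac{e^{nt\mu}}{n!}
\int\psi(X)\psi(Y)\prod_{i=1}^ng(\sigma_i)\,W(\rd\sigma_i).
\ee
On the right the paths have duration $t-2s$, and $X$ and $Y$ are their initial and
final positions. When $s=t_1$ we may keep their mutual interaction $e^{-U}$ in the
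integral.

{\it Step 2.} Let $\nu$ be a measure that gives each cell mass at most $c\beta s$,
so that $\phi:=p_s*\nu\le\beta/2$. The operator
$k=\int|p_s(\cdot-x)\rangle\langle p_s(\cdot-x)|\,\nu(\rd x)$ satisfies $k\le\phi$
by Jensen's inequality, and $\Tr k\le C\nu(\Lambda)/s$. For a single mode,
$\sum_nu^na^n(a^+)^n/n!=(1-u)^{-a^+a-1}$. Diagonalizing $k$, and writing $\Gamma$
for second quantization, we obtain
\begin{align}
\sum_n\frac1{n!}\int\psi^2\,\rd\nu^{\otimes n}
&=\frac{\langle\Gamma((1-k)^{-1})\rangle}{\det(1-k)}
\le e^{2\Tr k}\,\bE e^{2\sum_x\phi(x)}\nonumber\\
&\le\exp\Big(\frac{C(\beta+\Theta)\,\nu(\Lambda)}{\beta s}\Big).\label{gen}
\end{align}
Here we used $(1-k)^{-1}\le1+2\phi$ and $\int\bar\phi\le C\nu(\Lambda)/s$.

{\it Step 3.} Let $s=t_1$. Divide the points of each long loop into blocks of
between $1/3\beta$ and $1/\beta$ consecutive points. A point $x$ determines the
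segment whose middle third is $\sigma_x$. The blocks can be colored with a bounded
number $1/c_1$ of colors so that segments from different blocks of one color have
no common leg. Take at most one segment from each block of the best color. Jensen's
inequality gives $1+\beta\sum(e^f-1)\geq e^{\beta\sum f}$ for sums over a block,
and hence
\be\label{blocks}
\exp\Big(c_1\beta\sum_{x\ {\rm long}}f(\sigma_x)\Big)
\le\sum_\cI\prod_{\sigma\in\cI}\beta\big(e^{f(\sigma)}-1\big).
\ee

{\it Step 4.} Take $f=(2/c_1){\bf 1}(\sigma(0)\in\cD)$, and put
$d(X)=\sum_i{\rm dist}(x_i,\cD)$. By the Schwarz inequality,
$$
\int_{X\in\cD^n}e^{-U}\psi(X)\psi(Y)\,\rd W^{\otimes n}
\le\sup_{X\in\cD^n}\big({\rm E}_X\,e^{-2U+d(Y)}\big)^{1/2}\int\psi(X)^2e^{-d(X)}\rd X .
$$
The expectation is at most $C^n({\rm E}_Xe^{-U})^{1/2}$. Given $\alpha>0$, we apply
Lemma~\ref{lm:rep} with $K$ large. Then \eqref{cut}--\eqref{blocks}, with
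$\nu(\rd x)=\alpha\beta e^{-{\rm dist}(x,\cD)}\rd x$, give for small $\alpha$
$$
\log\bE e^{2\beta N_{\rm l}(\cD)}\le(C_\alpha\beta M+C\alpha\Theta)|\cD| .
$$
Together with \eqref{short} and the Schwarz inequality, this yields
$\Theta\le C_\alpha\beta M+C\alpha\Theta$. Thus $\Theta\le C\beta M$, and (a) is
proved.

For (b) and (c), insert $2\psi(X)\psi(Y)\le\psi(X)^2+\psi(Y)^2$ in \eqref{cut}.
Apply \eqref{gen} to the initial and the final marginal of $e^{t\mu}g\,W$. In case
(c) we take $g=\beta(e^f-1)$ and use \eqref{blocks}. \epf

\section{The collision problem}

Two legs {\it meet} if their distance is at most $e^{-M}$ at some time. Two paths
meet if two of their legs do. For a planar path $\omega$ on a time interval of
length $s\le\beta$, let $\cp(\omega)$ be the $W$-measure of the paths on that
interval that meet $\omega$. If $\omega$ is Brownian, ${\rm E}\cp(\omega)$ is the
mean area of the Wiener sausage of radius $e^{-M}$ for the generator $2\Delta$. For
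standard planar Brownian motion up to time $1$, the sausage of radius $r\to0$ has
mean area $(\pi+o(1))/|\log r|$ \cite{Sp}. By scaling, for $s\geq M^{-200}$,
\be\label{spitzer}
{\rm E}\cp(\omega)=(4\pi+o(1))\,s/M,\qquad{\rm E}\cp(\omega)^2\le Cs^2 .
\ee
The second bound uses only the diameter of the sausage.

Divide time into {\it steps} of a length $s_0\in[M^{-40},2M^{-40}]$ that divides
$\beta/4$. The capacity is subadditive. Splitting a step into $M^{60}$ equal parts
and using \eqref{spitzer} and Chebyshev's inequality, we find $\epsilon_M\to0$ such
that a Brownian path satisfies
\be\label{reg}
\cp(\omega|_J)\le(4\pi+\epsilon_M)\,s_0/M
\ee
on a given step $J$, except with probability $CM^{-56}$. A leg, or a part of one,
is {\it regular} if \eqref{reg} holds on all of its steps and
$|\omega(t)-\omega(t')|\le|t-t'|^{1/3}$ whenever $|t-t'|\le\beta/4$. A Brownian leg
is irregular with probability at most $M^{-10}$. A regular leg has diameter at most
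$4\beta^{1/3}$.

Let $\tau>0$ be a small constant, to be fixed in Section~\ref{sec:rec}.

\begin{lemma}\label{lm:coll}
Let $\sigma$ be a planar Brownian bridge from $x$ to $y$, where $|x|,|y|\le20$, of
duration $t\in[\tau,2\tau]\cap\beta\bN$. Let $q_u$ be the density of $\sigma(u)$ and
put $v(u)=\min(u,t-u)$.

{\rm(a)} Two legs of $\sigma$ meet with probability at most $\lambda t+o(1)$.

{\rm(b)} Let $\omega_k$ be fixed regular legs within distance $\log M$ of the
origin, with $|\omega_k(0)-x|\geq M^{-4}$ and $|\omega_k(\beta)-y|\geq M^{-4}$. Then
$\sigma$ meets one of them with probability at most
\be\label{quenched}
o(1)+\frac{4\pi+o(1)}M\int_{v(u)\geq M^{-13}}\sum_kq_u\big(\omega_k(u\ {\rm mod}\ \beta)\big)\,\rd u .
\ee

{\rm(c)} Let $\sigma'$ be an independent bridge of the same kind from $x'$ to $y'$,
with $|x-x'|\geq M^{-4}$ and $|y-y'|\geq M^{-4}$. Then $\sigma$ meets $\sigma'$ with
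probability $o(1)$.
\end{lemma}

\pf (a) Write $\sigma(u)=x+{\sf B}(u)-(u/t)({\sf B}(t)+x-y)$ with a Brownian motion
$\sf B$. Fix $1\le k<t/\beta$ and a step $J$. On $J$, the increments of
$\sigma(u+k\beta)-\sigma(u)$ are the difference of the increments of $\sf B$ on
$J+k\beta$ and on $J$. Given these increments, its initial value is Gaussian with
density at most $(1+o(1))/(4\pi k\beta(1-k\beta/t))$. There are $(t-k\beta)/s_0$
steps to consider. By \eqref{spitzer}, the probability of a meeting at lag $k$ is
at most $(1+o(1))t/(k\beta M)$. Sum over $k$ and use \eqref{scale}.

(b) On its first two thirds, and on its last two thirds run backwards, the bridge
has a density at most $C_\tau$ with respect to Brownian motion. So all its legs are
regular with probability $1-o(1)$, and we restrict to this event. The H\"older
bounds exclude a meeting when $v(u)\le2M^{-13}$. On any remaining step
$J=[u,u+s_0]$, the law of $\sigma|_J$ has the density
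$$
p_u(x-\sigma(u))\,p_{t-u-s_0}(\sigma(u+s_0)-y)/p_t(x-y)
$$
with respect to $W$. If $\sigma$ meets $\omega_k$ during $J$, both ends of
$\sigma|_J$ are within $3s_0^{1/3}$ of every position of $\omega_k$ in that step.
Since $s_0^{1/3}M^{13}\log M\to0$, the density is then
$(1+o(1))\,q_{u'}(\omega_k(u'\ {\rm mod}\ \beta))$ for every $u'\in J$. Now use
\eqref{reg} and sum over $J$ and $k$.

(c) With probability $1-o(1)$ the legs of $\sigma'$ satisfy the hypotheses of (b).
Let $v'$ be the analogue of $v$ for $\sigma'$. Then
${\rm E}\,q_u(\sigma'(u'))\le C/(v(u)+v'(u'))$. For the first and the last leg of
$\sigma'$ we bound this by $C/v(u)$, and for the other legs by
$C(v(u)v'(u'))^{-1/2}$. The mean of the integral in \eqref{quenched} is thus at most
$C(\log M+1/\beta)=o(M)$. \epf

A long point $x$ is {\it slow} if $\sigma_x$ stays within distance $1/10$ of $x$ up
to time $4\tau$, and {\it fast} otherwise. Put $r_0=(\log M)^{-2}$, and fix a grid
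of squares of side $\tau^2$. An edge $e$ is {\it tame} if the following hold in the
disc of radius $10$ around $e$.
\begin{itemize}
\item[(T1)] Every leg that enters the disc is regular.
\item[(T2)] Distinct points are at distance at least $M^{-4}$.
\item[(T3)] A disc of radius $r\in[r_0,1]$ contains at most $K_0Mr$ points.
\item[(T4)] A square of the grid contains at most $(\lambda+\frac14)M\tau^4/4\pi$
points that are short or fast.
\end{itemize}

\begin{lemma}\label{lm:tame}
There is a constant $K_0$, independent of $\tau$, such that for small $\tau$ the
events ``$e$ is not tame'' have rate $o(1)$. Moreover, with probability $1-o(1)$
there are no points $x,x'$ with $|x|\le10$ and $|x+z-x'|<M^{-4}$.
\end{lemma}

\pf We treat the four conditions in turn, for a separated set $S$.

(T1) If this fails, then some leg, restricted to one of the intervals
$[0,\beta/2]$, $[\beta/4,3\beta/4]$, $[\beta/2,\beta]$, is irregular and comes
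within distance $11$ of $e$. By invariance under time shifts it suffices to treat
the middle interval. For an irregular path let $n$ be the number of $e\in S$ within
distance $11$ of it, and for a regular path let $n=0$. Put $g=M^n-1$. A path with
$n\geq2$ has diameter $d\geq50$, and $n\le d^2$. The diameter has tails
$Ce^{-cd^2/\beta}$. Hence $\|g\|\le CM^{-9}$ and $W(g)\le CM^{-9}|S|$. By
Lemma~\ref{lm:dens}(b) and Markov's inequality, the probability of such paths near
all $e\in S$ is at most $(2/M)^{|S|}$.

(T2) If this fails, one of $CM^8$ fixed discs of radius $2M^{-4}$ contains two
points. Choose such a disc for each $e\in S$ and shift time by $\beta/2$. Let $g$ be
$M^5$ times the indicator that the midpoint of the path lies in one of the chosen
discs. Lemma~\ref{lm:dens}(b) bounds the probability for this choice by
$(2M^{-10})^{|S|}$. Summing over the choices gives $(CM^{-2})^{|S|}$. The last
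assertion of the lemma follows in the same way, with one point in a disc and one in
its translate by $z$.

(T3) It suffices to test $Cr_0^{-2}$ discs near each $e$. Choose one of them,
$D_e$ of radius $r_e$, for each $e\in S$. Put $h=\alpha\sum_er_e^{-1}{\bf 1}_{D_e}$,
and let $f(\sigma)$ be $\beta$ times the sum of $h$ over the points of $\sigma$. For
Brownian paths of duration at most $4$, with any starting point,
$$
{\rm E}f\le C\alpha\sup_{r_0\le r\le2}\big(1+\beta/r+r|\log r|\big)\le C\alpha .
$$
The Markov property gives ${\rm E}f^n\le n!\,(C\alpha)^n$ and
$W(f^n)\le n!\,(C\alpha)^{n-1}W(f)$. Fix $\alpha$ small. Then $\|e^f-1\|\le c$ and
$W(e^f-1)\le C|S|$, so Lemma~\ref{lm:dens}(c) applies to the long points. For the
short loops we use $e^f-1\le fe^f$ and root the loop at the point counted by $f$.
Each half of a closed bridge has a bounded density with respect to Brownian motion,
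so $e^f$ has bounded mean. Therefore the short loops contribute at most
$C\log M\int h\le C\beta M|S|$ to $\bL(e^f-1)$. By \eqref{poisson} and the Schwarz
inequality,
$$
\log\bE\exp\Big(c\beta\sum_{e\in S}N(D_e)/r_e\Big)\le C\beta M|S| .
$$
For large $K_0$, all chosen discs are overfull with probability at most
$e^{-\beta M|S|}=M^{-|S|/\lambda}$. This outweighs the $(Cr_0^{-2})^{|S|}$ choices.

(T4) Choose one square near each $e\in S$, and let $D$ be their union. By
\eqref{short} with $u=1$, the event $N_{\rm s}(D)\geq(\lambda+\frac18)M|D|/4\pi$ has
probability at most $e^{-c\beta M|D|}$. Let $f$ be the indicator that a path starts
in $D$ and moves more than $1/10$ by time $4\tau$. Then $\|e^f-1\|\le Ce^{-c/\tau}$
and $W(e^f-1)\le Ce^{-c/\tau}|D|$. For small $\tau$, Lemma~\ref{lm:dens}(c) shows
that $D$ contains more than $M|D|/32\pi$ fast points with probability at most
$e^{-c\beta M|D|}$. There are $(C\tau^{-4})^{|S|}$ choices of $D$, and
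$\beta M\to\infty$. \epf

Suppose that the legs in \eqref{quenched} satisfy (T1) and (T3). Covering the plane
by discs of radius $\max(\sqrt v,r_0)$ gives
$M^{-1}\sum_kq_u\le C(v^{-1/2}+r_0/v)$. Since $r_0\log M\to0$, for every fixed
$\tau'\le\tau$
\be\label{ends}
\text{the range $v(u)\le\tau'$ contributes at most $C\sqrt{\tau'}+o(1)$ to \eqref{quenched}.}
\ee
In particular, the whole of \eqref{quenched} is at most $C\sqrt\tau+o(1)$.

\section{The insertion of long loops}

This is the step that requires $T<T_*$. A long loop gains the weight $e^\mu$ per
unit time. It loses $e^{-\lambda}$ by avoiding the short loops, and another
$e^{-\lambda}$ by avoiding itself. By \eqref{scale}, the gain is larger.

Let $K_1\geq4$. We call $e$ {\it poor} if the disc of radius $1/5$ around $e$
contains fewer than $K_1/\beta$ slow points.

\begin{lemma}\label{lm:poor}
Let $\tau$ be small. For every $K_1\geq4$, large $M$ and separated $S$, all edges of
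$S$ are tame and poor with probability at most $(2e^{-K_1})^{|S|}$.
\end{lemma}

\pf Let ${\cal L}_e$ be the set of loops with duration in $[K_1,2K_1]$ that stay
within distance $1/20$ of $e$. All their points are slow, so no such loop is present
if $e$ is poor. We claim that, for any configuration in which $e$ is tame and poor,
the loops of ${\cal L}_e$ that meet neither themselves nor the configuration have
$\bL$-measure at least $e^{K_1}/2$. Adding one of them for each $e\in S$ does not
change $U$. By \eqref{FK}, the claim therefore implies
$$
1\geq\bP(\text{exactly one loop in each }{\cal L}_e,\ e\in S)
\geq(e^{K_1}/2)^{|S|}\,\bP(\text{all $e\in S$ are tame and poor}).
$$

To prove the claim, fix a duration $m\beta\in[K_1,2K_1]$ and divide it into pieces
with durations in $[\tau,2\tau]\cap\beta\bN$. Restrict the positions at the
division times to the disc of radius $1/40$ around $e$. The integral of the heat
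kernels over these positions is at least the Dirichlet heat trace of the disc, hence
at least $e^{-C_0m\beta}$. We lose $o(1)$ by requiring that the positions be at
distance at least $M^{-4}$ from each other and from the $O(M)$ points nearby.

Given the positions, the pieces are independent bridges. Consider one of duration
$t$. It leaves the disc of radius $1/20$ with probability at most $Ce^{-c/\tau}$,
and it meets itself with probability at most $\lambda t+o(1)$. If it stays in that
disc, it can meet only legs that start within distance $1/10$ of $e$. By (T4), and
because $K_1/\beta=o(M)$, each square of the grid contains at most
$(\lambda+\frac14+o(1))M\tau^4/4\pi$ of their starting points. For $v(u)\geq\tau^3$
the Gaussian $q_u$ varies on a scale at least $\tau^{3/2}\gg\tau^2$. Comparing the
sum with an integral gives $(4\pi/M)\sum_kq_u\le\lambda+\frac12$ for such $u$. By
\eqref{ends}, the other $u$ contribute $C\tau^{3/2}+o(1)$. The piece thus stays in
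the disc and meets neither itself nor the configuration with probability at least
$$
1-(2\lambda+\tfrac12)t-C\tau^{3/2}-o(1)\geq e^{-(2\lambda+1)t},
$$
if $\tau$ is small. The number of pieces is bounded as $M\to\infty$. By
Lemma~\ref{lm:coll}(c), two of them meet with probability $o(1)$. Using
\eqref{scale}, we find that the measure in question is at least
$$
\sum_{K_1\le m\beta\le2K_1}\frac1m\,e^{m\beta(\mu-C_0-2\lambda-1)}-o(1)
\geq(\log2)\,e^{K_1}-o(1).
$$
This proves the claim. \epf

\section{The flow problem}

This section is independent of the Bose gas. Orient each edge of $E$ from its even
to its odd endpoint, and let $\dv k$ be the net outflow of $k\in\bR^E$. A random
environment $\Xi$ specifies finitely supported weights $w_e:\bZ\to[0,\infty)$ and an
integer function $q$ on the vertices. Put
$$
Z_\Xi(q')=\sum_{k\in\bZ^E,\ \dv k=q'}\ \prod_ew_e(k_e).
$$
We assume that $Z_\Xi(q)>0$. Given $\Xi$, let $k$ be a flow of divergence $q$, drawn
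with probability proportional to $\prod_ew_e(k_e)$. An edge $e$ is
{\it $\delta$-soft} if there is $t'_e\in\bR$ such that
$$
|\log w_e(k_e+i)-\log w_e(k_e)-t'_ei|\le\delta\qquad\text{for all integers }|i|\le1/\delta .
$$
Let ${\bf s}={\bf 1}_0-{\bf 1}_z$, where $z=(R,0)$ and $R\geq20$.

\begin{theorem}\label{thm:flow}
For every $\eta>0$ there is $\delta>0$, independent of $R$, with the following
property. Suppose that the events ``$e$ is not $\delta$-soft'' have rate at most
$\delta$ under the joint law of $(\Xi,k)$. Then, with probability at least $1/2$,
$$
Z_\Xi(q+{\bf s})+Z_\Xi(q-{\bf s})\geq R^{-\eta}Z_\Xi(q).
$$
\end{theorem}

Remark: If the flow were real valued, we could add to it a unit flow of energy
$O(\log R)$. We shall make it real valued by a sequence of Markov kernels that
preserve the divergence. The first kernel leaves integrality constraints only on a
sparse set. Each later kernel tries to remove one cluster of constraints, using an
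annulus around it.

\medskip
\pf We choose, in this order, a small absolute constant $\epsilon$, large integers
$J$ and $A$, and a small $\delta$. The plaquettes of the box will be called sites,
and an edge will be regarded as a bond between its two plaquettes. Distances are
$\ell^\infty$ distances. For a function $\varphi$ on the sites, $d\varphi(e)$ is its
value to the left of $e$ minus its value to the right, with the value $0$ outside
the box. Thus $\dv d\varphi=0$. We write $d^*$ for the adjoint of $d$.

\medskip
{\it Step 1. Passage to real flows.} Consider the abelian group
$$
\cG=\{(\varphi,j):\ \varphi_p\in\bR/\bZ,\ j\in\bR^E,\ j\equiv d\varphi\ {\rm mod}\ 1\}.
$$
Its Haar measure is Lebesgue measure in $\varphi$ times counting measure in $j$. For
a set $F$ of bonds and a set $P$ of sites, let $\cG(F,P)$ be the subgroup where
$j=0$ on $F$ and $\varphi=0$ on $P$. Put
$$
\chi(u)=\frac4{3A}\cos^4\Big(\frac{\pi u}{2A}\Big){\bf 1}(|u|<A).
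$$
Its sum over any coset of $\bZ$ is $1$. Independently of $(\Xi,k)$, draw
$(\varphi,j)\in\cG$ with density $\prod_e\chi(j_e)$. Given $\varphi$, the variables
$y_e=(A-|j_e|)^{-1}$ are independent, and
\be\label{y}
\bE(y_e^4\,|\,\varphi)\le CA^{-4},\qquad
(\log\chi)''(j_e+u)\geq-40y_e^2\quad\text{if }y_e|u|\le1/2 .
\ee
Represent $\varphi_p$ in $[0,1)$, and set $n=j-d\varphi\in\bZ^E$ and $m=k-n$. Then
$\dv k=\dv m+\dv j$.

We apply this randomization, and all later ones, to the weight $\prod_ew_e(k_e)$ on
the whole of $\bZ^E$. They preserve the total weight $Z_\Xi(q')$ of each sector
$\dv m+\dv j=q'$. Probabilities always refer to the sector $q$.

Let $t_e=\log(w_e(m_e+1)/w_e(m_e))$ if both weights are positive, and $t_e=0$
otherwise. Assign each bond to one of its sites. For fixed $(\Xi,m)$ the weight has
the density $\Omega(j)\prod_pr_p$ on $\cG$, where
$$
\Omega(j)=\prod_e\chi(j_e)e^{t_ej_e},\qquad
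r_p=e^{-\varphi_p\,d^*t(p)}\prod_{e\text{ assigned to }p}w_e(m_e+n_e)\,e^{-t_en_e}.
$$
The factor $r_p$ is a function of $\varphi_p$ and of $j$ on the four bonds at $p$.
Let $\underline r_p$ be its infimum over $\varphi_p$ and $|j_e|<A$. Declare each $p$
{\it pinned}, independently, with probability $1-\underline r_p/r_p$. Let $P_0$ be
the set of pinned sites and $F_0$ the set of bonds at these sites.

A measure on $\cG$ is of {\it type} $(F,P)$ if it equals $\Omega\nu$ with $\nu$
invariant under $\cG(F,P)$. The bonds of $F$ are called frozen. For fixed
$(\Xi,m,P_0)$ the weight is of type $(F_0,P_0)$, because $r_p$ has been replaced by
the constant $\underline r_p$ for $p\notin P_0$, and by $r_p-\underline r_p$ for
$p\in P_0$.

We claim that, for $\delta$ small,
\be\label{pin}
\bP(S\subset P_0)\le\epsilon^{|S|}\qquad\text{for every set $S$ of sites.}
\ee
Sites with a bond that is not soft have small rate. If the four bonds at $p$ are
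soft, then $|t_e-t'_e|\le2\delta$, and $p$ is pinned with probability at most
$CA\delta+|d^*t'(p)|$. It remains to treat such sites with
$|d^*t'(p)|>\sqrt\delta$. Let $\rho_p^\pm$ be the factors by which
$\prod_ew_e(k_e)$ changes under $k\mapsto k\pm\lfloor1/\delta\rfloor d{\bf 1}_p$. At
these sites $\rho_p^++\rho_p^-\geq\exp(\delta^{-1/2}-1)$. For sites without common
bonds, $\bE\prod_{p\in S}(\rho_p^++\rho_p^-)\le2^{|S|}$, since the shifts preserve
the divergence. So these sites also have small rate, and \eqref{pin} follows.

\medskip
{\it Step 2. One attempt.} The {\it history} consists of $(\Xi,m,P_0)$ and the
outcomes of the attempts made so far. Suppose that its weight $\Omega\nu$ is of type
$(F,P)$. Let $Q$ be a square of sites and $u$ a function, both determined by the
history, such that
\be\label{admissible}
u=0\text{ outside $Q$ and on its boundary},\qquad u=1\text{ on }P\cap Q,\qquad
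du=0\text{ on }F.
\ee
Put $g_s=(su,s\,du)\in\cG$, and note that $g_1\in\cG(F,P)$. Let
$\underline\Omega(j)=\min_{0\le s\le1}\Omega(j-s\,du)$. Draw $s$ uniformly from
$[0,1]$. With probability $\underline\Omega(j+s\,du)/\Omega(j)$, add $g_s$ to
$(\varphi,j)$ and record a success. Otherwise leave $(\varphi,j)$ unchanged and
record a failure. In the latter case record also whether
\be\label{smooth}
40J^2\sum_ey_e^2\,du(e)^2\le1 .
\ee
A failure with \eqref{smooth} is called an {\it accident}. Let $F'$ consist of $F$
and all bonds with both ends in $Q$.

After either kind of failure the weight is of type $(F',P)$, since it has been
multiplied by a function of $j|_{F'}$. After a success the weight is
$\underline\Omega\bar\nu$, where $\bar\nu$ is the average of the translates of $\nu$
by $g_s$, $0\le s\le1$. This measure is invariant under $\cG(F,P)$ and under every
$g_s$. If $(\vartheta,f)\in\cG(F',P\setminus Q)$, then $\vartheta$ is a constant $s$
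on $Q$, and $(\vartheta,f)-g_s\in\cG(F,P)$. Moreover $\underline\Omega/\Omega$
depends only on $j|_{F'}$. Hence after a success the weight is of type
$(F',P\setminus Q)$. In all cases $j$ keeps its original value on the bonds that are
not frozen.

Given the history, an accident has probability at most $2\epsilon$. To see this, put
$\phi(s)=\log(\Omega(j+s\,du)/\Omega(j))$. Invariance of $\nu$ under $g_{\pm J}$
shows that $e^{\phi(\pm J)}$ have conditional mean at most $1$. So
$\phi(\pm J)\le\log(2/\epsilon)$, except with probability $\epsilon$. By \eqref{y},
condition \eqref{smooth} gives $\phi''\geq-J^{-2}$ on $[-J,J]$. These two facts imply
$J|\phi'(0)|\le\log(2/\epsilon)+1/2$. For $J$ large, it follows that
$\phi\geq-\epsilon$ on $[-1,1]$, and the attempt succeeds with probability at least
$1-\epsilon$.

\medskip
{\it Step 3. The order of the attempts.} Let $a_i=i+10$, $L_0=2$,
$L_{i+1}=4^{a_i}L_i$ and $D_i=2^{a_i+2}L_i$. Let $I$ be the largest index with
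$L_I\le R/10$. We go through the levels $i=0,\dots,I-1$, and we write $P_i$ for the
set of sites still pinned at the start of level $i$. An {\it island} of level $i$ is
a nonempty subset of $P_i$, of diameter at most $L_i$, whose distance from the rest
of $P_i$ and from the boundary of the box exceeds $L_{i+1}/10$. Give each island a
center $o$ on a fixed grid of sites of mesh $L_i$, within distance $L_i/2$ of one of
its sites. Let $Q(o,r)$ be the square of radius $r$ around $o$. For each island we
make attempts with $Q=Q(o,2r)$ and $r=2L_i,4L_i,\dots,2^{a_i}L_i$, and we stop at the
first success. We must construct the functions $u$.

Call $Q(o,2^{a_i+1}L_i)$ a square of level $i$. These squares have diameter $D_i$
and mutual distances at least $L_{i+1}/20$. Give length $0$ to the bonds inside
squares of level less than $i$, and length $1$ to all other bonds. The resulting
distance $d_i$ satisfies
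\be\label{fpp}
d_i(p,p')\geq|p-p'|/2\qquad\text{if }|p-p'|\geq L_i\text{ or }i=0 .
\ee
Indeed, suppose that this holds at level $i$ with a constant $\alpha_i$ in place of
$1/2$, where $\alpha_0=1$. Take a path whose ends are at distance $n\geq L_{i+1}$.
Successively erase its part between the first and the last visit to a square of
level $i$. If $l$ parts are erased, then $l+1$ pieces remain, and they use no bond
of such a square. Their displacements have a sum $\Sigma\geq n-lD_i$. All but the
first and the last displacement are at least $L_{i+1}/20$. So either $\Sigma\geq n$
or $l\le21n/L_{i+1}$. The length of the path is at least
$\alpha_i(\Sigma-2L_i)\geq\alpha_in(1-23D_i/L_{i+1})$. Since
$\sum_i23D_i/L_{i+1}=23/128$, we obtain \eqref{fpp}.

Now take
$$
u(p)=\min\Big(1,\ \frac2r\,d_i\big(p,\{p':|p'-o|\geq2r\}\big)\Big).
$$
By \eqref{fpp}, $u=1$ on $Q(o,r)$, and clearly $|du|\le2/r$. The only pinned sites in
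$Q(o,2r)$ are those of the island. A frozen bond in $Q(o,2r)$ lies either in
$Q(o,r)$ or in a square of lower level; the latter squares contain the bonds at all
sites of $P_0\setminus P_i$. Thus \eqref{admissible} holds.

\medskip
{\it Step 4. Pinned sites disappear.} The annulus of an attempt is the set of bonds
of $Q(o,2r)$ that are not in $Q(o,r)$. Call it {\it rough} if
$160J^2r^{-2}\sum y_e^2>1$, where the sum is over the annulus and uses the original
$j$. Every failure is an accident or has a rough annulus. Given the original
$\varphi$, disjoint annuli are rough independently, and for $A$ large each has
probability at most $\epsilon$, by \eqref{y}.

Let ${\cal F}(i,o)$ be the event that $a_i$ attempts with center $o$ are made at level
$i$ and all fail. We give it the size $a_i$ and the support $Q(o,2^{a_i+1}L_i)$. We
give the event $\{p\in P_0\}$ the size $1$ and the support $\{p\}$. A collection of
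such events with disjoint supports and total size $n$ has probability at most
$\zeta^n$, where $\zeta=2(2\epsilon)^{1/3}$. Indeed, there are at most $2^n$ ways to
attribute the failures to accidents and to roughness. For each of them, at least
$n/3$ of the conditions are of the same kind. We then use \eqref{pin}, the
conditional bound of Step 2, or the independence of the annuli.

Define the {\it witnesses} of level $i$ for a site $p$ recursively. At level $0$ the
only witness is $\{p\in P_0\}$. A witness of level $i+1$ is either a single event
${\cal F}(i,o)$ with $|o-p|\le2L_i$, or the union of witnesses of level $i$ for $p$
and for a site $p'$ with $L_i/2<|p-p'|\le L_{i+1}/8$. By induction, the supports in a
witness of level $i$ lie within distance $L_i/4$ of $p$, and they are disjoint.

If $p\in P_i$ is at distance at least $L_i$ from the boundary, then one of its
witnesses of level $i$ occurs. For the induction step, let $p\in P_{i+1}$. If no
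$p'\in P_i$ is at a distance in the above range, then $P_i\cap Q(p,L_i/2)$ is an
island, and all its attempts have failed.

Let $\pi_i$ be the supremum, over squares of side $L_i$, of the sum of
$\zeta^{\rm size}$ over all distinct witnesses of level $i$ for the sites of the
square. Then
$$
\pi_0\le C\zeta,\qquad\pi_{i+1}\le(C16^{a_i}\pi_i)^2+C(16\zeta)^{a_i}.
$$
For any sufficiently small $\zeta'$, induction gives $\pi_i\le(\zeta')^{a_i}$ once
$\epsilon$ is small enough. We fix $\epsilon$ so that the following event has
probability at least $1-C\sum_i16^{a_i}\pi_i\geq9/10$:
\be\label{good}
P_I\cap[-5R,5R]^2=\emptyset,\qquad
{\rm dist}(P_i,\{0,z\})>10L_{i+1}\quad\text{for all }i<I .
\ee

{\it Step 5. The source and the sink.} Fix a final history that satisfies
\eqref{good}, and let $(F,P_I)$ be its type. Put
$c_e=8/(1+{\rm dist}(e,\{0,z\}))$. We claim that there is a real flow $f$, supported
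in $[-4R,4R]^2$, with
$$
\dv f={\bf s},\qquad|f_e|\le c_e,\qquad f=0\text{ on }F .
$$
By the max-flow min-cut theorem, it suffices to show that $\sum_{e\notin F}c_e\geq1$
on every minimal cut between $0$ and $z$ in this smaller box. Such a cut is a dual
circuit around one of the two vertices, or a dual path between boundary points. It
crosses an edge from $(l,0)$ to $(l+1,0)$ with $0\le l<R$. From there it reaches the
distance $n=\min(l+1,R-l)$. Its part up to the first such time stays within distance
$2n+1$ of $\{0,z\}$. Let $i\le I$ be maximal with $L_i\le n$, or $i=0$ if $n=1$. By
\eqref{good}, all frozen bonds of this part lie in squares of level less than $i$. By
\eqref{fpp}, it has at least $n/2$ other bonds, and each has $c_e\geq2/n$. This
proves the claim.

The difference between $f$ and the unit flow along the segment $[0,z]$ is
$d\vartheta$, with $\vartheta$ supported in $[-4R,4R]^2$. Hence
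$(\vartheta,f)\in\cG(F,P_I)$. The weight of our history in the sector $q\pm{\bf s}$
is therefore the integral of $\Omega(j\pm f)\,\rd\nu$ over the sector $q$.

We have $\sum c_e^2\le C\log R$ and $\sum c_e^4\le C$. By \eqref{y}, for $A$ large
depending on $\eta$, the original $j$ satisfies
\be\label{good2}
\max_ey_ec_e\le1/2,\qquad20\sum_ey_e^2c_e^2\le\eta\log R
\ee
with probability at least $9/10$. In that case \eqref{y} gives
$$
\Omega(j+f)+\Omega(j-f)\geq2\big(\Omega(j+f)\Omega(j-f)\big)^{1/2}\geq2R^{-\eta}\Omega(j).
$$
Summing over the histories, we find
$$
Z_\Xi(q+{\bf s})+Z_\Xi(q-{\bf s})\geq2R^{-\eta}Z_\Xi(q)\,
\bP\big(\text{\eqref{good} and \eqref{good2} hold}\,\big|\,\Xi\big).
$$
The last probability has mean at least $4/5$. It is thus at least $1/2$ with
probability at least $1/2$. \epf

\section{The reconnection}\label{sec:rec}

We now find a flow of the above kind in the loop gas. Given $\eta$, take $\delta$
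from Theorem~\ref{thm:flow}. We then choose, in this order, a large integer $B$, a
small $\tau$, a large integer $K_*\geq B$, a large $K_1$, and finally $M$.

{\it Cuts.} Cut the loops at each point independently with probability $\beta/\tau$.
From now on a segment is the part of a loop between two consecutive cuts. A segment
from $x$ to $y$ has the weight
$$
\cK_{xy}=\sum_{m\geq1}\frac\beta\tau\Big(1-\frac\beta\tau\Big)^{m-1}e^{m\beta\mu}W^{m\beta}_{xy}.
$$
For finite sets $X$ and $Y$, let $G(X,Y)$ be the total weight, including $e^{-U}$, of
the uncut loops together with segments that join $X$ bijectively to $Y$. Write
$\rd X=\sum_n\rd x_1\cdots\rd x_n/n!$. In the formula for $\gamma$ we cut the open
path at its interior points in the same way. This gives
\be\label{G}
Z=\int G(X,X)\,\rd X,\qquad
\frac\beta\tau\,Z\gamma(x'-x)=\int G(X\cup\{x'\},X\cup\{x\})\,\rd X .
\ee

{\it Marks.} For a vertex $u$ let $Q_u=\{x:|x-u|_1<1\}$. These squares have area $2$.
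They are disjoint for even $u$, and also for odd $u$. If the edge $e$ goes from $u$
to $v$, then $Q_u\cap Q_v$ contains the disc of radius $1/3$ around $e$. We say that
$(x,y)$ lies on $e$ if $x\in Q_u$ and $y\in Q_v$. For such a pair, choose a duration
uniformly in $[\tau,2\tau]\cap\beta\bN$, take a planar bridge from $x$ to $y$, and
condition it to stay within distance $3$ of $e$. Call the resulting law
$\widehat W_{xy}$. The conditioning event has probability at least $1/2$. On the
paths that $\widehat W_{xy}$ allows, $\rd\widehat W_{xy}/\rd\cK_{xy}$ lies between
two positive constants independent of $M$. Fix $\kappa=\kappa(\tau)$ so that $\kappa$
times this density is at most $1$. Mark each segment whose ends lie on an edge,
independently, with this probability. A marked segment has the weight
$\kappa\widehat W_{xy}$.

{\it Mobile segments.} Let $K_e$ be the number of marked segments on $e$. If
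$K_e\geq K_*$, choose $k_e$ uniformly from $\{0,\dots,B\}$, and declare a uniformly
chosen set of $k_e$ of them {\it mobile}. Otherwise put $k_e=0$. Let $b_e=K_e-k_e$.
The uncut loops and the segments that are not mobile, with their marks, form the
{\it background}. The initial and final positions of mobile segments are called
entrances and exits.

{\it The table.} To each pair $(x,y)$ of an entrance and an exit that lies on an edge
we attach a path, its {\it entry}. If a mobile segment goes from $x$ to $y$, it is the
entry. Otherwise the entry is an independent sample from $\widehat W_{xy}$, called a
{\it ghost}. There are at most $16B^2$ entries on an edge. An entry is {\it clean} if
it meets neither itself, nor the background, nor an entry that has both a different
entrance and a different exit. An edge is {\it open} if $b_e\geq K_*$ and all its
entries are clean.

Let $\pi$ be the matching of entrances to exits defined by the mobile segments.
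Mobile segments and ghosts have the same reference law $\widehat W_{xy}$. Given the
cut points, the background and the table, the weight of $\pi$ is therefore
proportional to $e^{-U}$ times the probabilities of selecting its mobile segments. On
an open edge this probability is $(B+1)^{-1}\binom{b_e+k_e}{k_e}^{-1}$ for
$k_e\le B$, and $0$ otherwise.

Let $\Xi$ consist of the cut points, the background, the table, and the pairs of $\pi$
on edges that are not open. Entrances and exits that are not in these pairs are called
free. Let $n_u$ be the number of free entrances in $Q_u$ if $u$ is even, and of free
exits if $u$ is odd. Given $\Xi$, the interaction $U$ is the same for all matchings of
the free points along open edges. The number of such matchings with prescribed $k_e$
is $\prod_un_u!/\prod_ek_e!$. Reset $k_e$ to $0$ on the edges that are not open. Then
$(\Xi,k)$ is as in Theorem~\ref{thm:flow}, with
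\be\label{weights}
q(u)=\begin{cases}n_u,&u\text{ even},\\-n_u,&u\text{ odd},\end{cases}\qquad
w_e(k)=\begin{cases}{\bf 1}(0\le k\le B)/(b_e+k)!\,,&e\text{ open},\\
{\bf 1}(k=0),&\text{otherwise.}\end{cases}
\ee

\begin{lemma}\label{lm:soft}
The parameters can be chosen so that the events ``$e$ is not $\delta$-soft'' have
rate at most $\delta$.
\end{lemma}

\pf On $\{0,\dots,B\}$ the function $\log(b_e+k)!$ is affine up to an error
$CB^2/b_e$. For large $K_*$, an open edge with $1/\delta\le k_e\le B-1/\delta$ is
therefore soft. By Lemmas~\ref{lm:tame} and \ref{lm:poor}, the edges that are poor or
not tame have arbitrarily small rate. We show the same for four more families.

{\it Case 1.} $K_e\geq K_*$, but the number of mobile segments on $e$ is not in
$[1/\delta,B-1/\delta]$. These numbers are chosen independently, so the rate is at
most $4/\delta B$.

{\it Case 2.} $e$ is not poor, but $K_e<K_*+B$. The slow points near $e$ provide at
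least $cK_1$ disjoint parts of loops, each of duration $4\tau$, that stay within
distance $3/10$ of $e$. Each part contains a marked segment on $e$ with probability at
least $c_\tau>0$. Given the loops, these events are independent, also for different
edges of a separated set. The rate tends to $0$ as $K_1\to\infty$, uniformly for
large $M$.

{\it Case 3.} $e$ is tame, and a mobile segment on $e$ meets itself or another leg of
the configuration. For a separated set $S$, choose one mobile segment on each $e\in S$,
and condition on everything except the ghosts and these paths. The chosen paths become
independent, with laws proportional to $e^{-U}\widehat W_{xy}$. Since $e^{-U}$ is
maximal when there is no meeting, a meeting is at most as likely as under
$\widehat W_{xy}$. Tameness implies that the other legs near $e$, which are now fixed,
satisfy (T1), (T3) and the hypotheses of Lemma~\ref{lm:coll}(b). By that lemma and
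\eqref{ends}, the probability for $S$ is at most $(CB\sqrt\tau+o(1))^{|S|}$.

{\it Case 4.} $e$ is tame, and a ghost on $e$ is not clean. Condition on the loops and
on the mobile segments. The ghosts are then independent. A ghost need not avoid the two
mobile segments that share its entrance or its exit. By (T2), all other legs near $e$
satisfy the hypotheses of Lemma~\ref{lm:coll}(b), and the ghosts that it must avoid
satisfy those of Lemma~\ref{lm:coll}(c). The probability for a separated set $S$ is
thus at most $(CB^2\sqrt\tau+o(1))^{|S|}$.

Suppose that all edges within distance $7$ of $e$ are tame, are not poor, and fall
under none of these cases. Then $e$ is open and soft. The rules for rates at the end of
Section~\ref{sec:main} complete the proof. \epf

\noindent{\bf Proof of Theorem~\ref{main}(a).} We begin with the lower bound. For each
entrance $x\in Q_z$ introduce the spare entrance $x-z\in Q_0$, and for each entrance
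$x\in Q_0$ the spare entrance $x+z\in Q_z$. Attach independent ghosts to them as
before. Let $\cal A$ be the event that none of these ghosts meets itself, the
background, or an entry of the original table with a different exit. By the last
assertion of Lemma~\ref{lm:tame} and the argument of Case 4, we may assume that
$\bP({\cal A})\geq3/4$.

For $x\in X\cap Q_z$, let $X^x$ be the set $X$ with $x$ replaced by $x-z$. Integrating
\eqref{G} over $Q_z$ gives
\be\label{move}
\frac{2\beta}\tau\,Z\gamma(z)=\int\sum_{x\in X\cap Q_z}G(X^x,X)\,\rd X .
\ee
Introduce marks, mobile segments and ghosts in $G(X^x,X)$ by the same rules; this does
not change its value. Keep the terms in which $x-z$ is an entrance. Their backgrounds
are exactly those of $G(X,X)$ in which $x$ is an entrance. Their tables are obtained by
replacing the entries of $x$ with those of the spare entrance $x-z$.

Suppose that $\cal A$ holds and that $x$ is free in $\Xi$. Keep the pairs fixed by
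$\Xi$, and match the remaining points along open edges, with $x-z$ in place of $x$.
This leaves $U$ unchanged, and different choices give different terms of $G(X^x,X)$. By
the count that led to \eqref{weights}, the weight of these matchings, divided by the
weight of the original ones, is
$$
\frac{n_0+1}{n_z}\,\frac{Z_\Xi(q+{\bf s})}{Z_\Xi(q)} .
$$
There are $n_z$ choices of $x$, and $Z_\Xi(q+{\bf s})=0$ if $n_z=0$. We insert this in
\eqref{move} and repeat the argument with $0$ and $z$ exchanged. Lemma~\ref{lm:soft}
and Theorem~\ref{thm:flow} give
\be\label{lower}
\frac{4\beta}\tau\,\gamma(z)\geq\bE\Big[{\bf 1}_{\cal A}\,
\frac{Z_\Xi(q+{\bf s})+Z_\Xi(q-{\bf s})}{Z_\Xi(q)}\Big]\geq\frac14R^{-\eta}.
\ee

For the upper bound, let $0<\alpha\le1/2$ and put
$$
\phi(x)=\alpha\Big[\log\frac{R}{2\max(|x|,1)}\Big]_+,\qquad\Phi(X)=\sum_{x\in X}\phi(x).
$$
Let $\mathsf k(X,Y)\geq0$ be the symmetric kernel of $e^{-\beta(H-\mu\cN)/2}$, and let
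$D$ be the unit disc. For $x\in X\cap D$, let $X'$ be $X$ with $x$ replaced by $x+z$.
Then
$$
|D|\,Z\gamma(z)=\iint\sum_{x\in X\cap D}\mathsf k(X,Y)\,\mathsf k(X',Y)\,\rd X\,\rd Y .
$$
Insert $1=(R/2)^{-\alpha}e^{\Phi(X)-\Phi(Y)}e^{\Phi(Y)-\Phi(X')}$ and apply the Schwarz
inequality twice:
$$
\gamma(z)\le CR^{-\alpha}\big(\bE N(D)^2\big)^{1/2}\,Z^{-1/2}
\big\|e^{2\Phi}e^{-\beta(H-\mu\cN)/2}e^{-2\Phi}\big\|_{\rm HS}.
$$
By Lemma~\ref{lm:dens}(a), $\bE N(D)^2\le CM^2$. The conjugated semigroup has a
generator with real part $H'=H-\mu\cN-4\sum_i|\nabla\phi(x_i)|^2$. Apply the resulting
norm bound to all antisymmetric tensor powers, in each particle number sector. It shows
that the singular values of the operator are weakly log-majorized by the eigenvalues of
$e^{-\beta H'/2}$. Its squared Hilbert--Schmidt norm is therefore at most
$$
\Tr e^{-\beta H'}\le Z\,\bE e^{4\beta\sum_x|\nabla\phi(x)|^2}\le Z\,R^{C\beta M\alpha^2},
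$$
by the Golden--Thompson inequality and Lemma~\ref{lm:dens}(a). The choice
$\alpha=c/\beta M$ gives
\be\label{upper}
\gamma(z)\le CMR^{-c/\beta M}.
\ee

To return to the original units, we divide $\gamma$ by $\ell^2$. The quantity
$1/\beta\ell^2$ is the original temperature $T$, and $M/\ell^2$ is comparable to
$\varrho$. Finally, $R$ is comparable to the original distance divided by $\xi$. Thus
\eqref{lower} and \eqref{upper} are the two bounds of the theorem. \epf

\end{document}
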